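# Integrality of genus one Gopakumar–Vafa invariants of Calabi–Yau fivefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the 2008 conjecture of Pandharipande and Zinger that the genus one Gopakumar–Vafa type invariants of every Calabi–Yau fivefold are integers. We also prove that $\exp(24F_1)$ has integer coefficients for a Calabi–Yau manifold of any dimension, where $F_1$ is the genus one Gromov–Witten series.

## 1. Introduction

Let $X$ be a smooth complex projective $n$-fold with $K_X\cong\mathcal O_X$ and $n\ge3$. Write $N_{1,\beta}$ for its genus one Gromov–Witten invariant in a nonzero effective class $\beta\in H_2(X,\mathbb Z)$. Put
$$F_1=\sum_{\beta}N_{1,\beta}q^\beta,\qquad G(q)=\sum_{d\ge1}\frac{\sigma(d)}dq^d=-\sum_{k\ge1}\log(1-q^k),$$
where $\sigma(d)$ is the sum of the divisors of $d$.

For $n=5$, Pandharipande and Zinger [PZ] define virtual counts $n_{1,\beta}\in\mathbb Q$ of elliptic curves by
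$$F_1=\sum_\beta n_{1,\beta}\,G(q^\beta)-\frac1{24}\sum_\beta e_\beta\log(1-q^\beta).\tag{1}$$
Here $e_\beta$ is their virtual value of $\int(2c_2-c_1^2)$ over the surface parametrizing rational curves of class $\beta$. It is computed recursively from genus zero invariants (see §2). They conjecture that every $n_{1,\beta}$ is an integer [PZ, Conjecture 1].

**Previous results.**

- Genus zero integrality was proved in all dimensions by Ionel and Parker [IP]. Chou [Ch] gave a K-theoretic proof.
- For threefolds, integrality in all genera is proved in [IP].
- For fourfolds, the genus one conjecture of Klemm and Pandharipande [KP] was proved in November 2026 by Karpov and Thimm [KT]. They deduce it from a correspondence with $\mathrm{DT}_4$ stable pair invariants, a theory special to dimension four.
- For fivefolds, the conjecture was checked to degree 200 for local $\mathbb P^2$ and to degree 100 for the septic [PZ]. Popa [Po] checked it to degree 100 for all complete intersections in projective space.

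I know of no earlier general integrality theorem of this kind in genus one for any $n\ge5$.

**Theorem A.** *For every Calabi–Yau fivefold and every $\beta$, we have $n_{1,\beta}\in\mathbb Z$. Moreover $e_\beta\in3\mathbb Z$, so $\exp(8F_1)$ has integer coefficients.*

**Theorem B.** *In any dimension, define $\nu_\beta$ by $F_1=\sum\nu_\beta G(q^\beta)$. Then $24\nu_\beta\in\mathbb Z$. Equivalently, $\exp(24F_1)$ has integer coefficients. Modulo $\mathbb Z$, each $\nu_\beta$ is a universal linear combination of integrals over genus zero moduli spaces.*

Theorem B confirms the denominator suggested for $n\ge6$ in [PZ, §0.5]. We do not claim an enumerative definition of $n_{1,\beta}$ in those dimensions.

**Method.** Our approach resembles an idea of Cao and Toda [CT]. They propose to read off the genus one invariants of a fourfold from an auxiliary invariant, to which elliptic curves contribute a divisor sum. They compute the contribution of rational curves on the universal curve of an ideal family. They then prove that a constraint found in this ideal setting holds on every fourfold.

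Our auxiliary invariant is the Euler characteristic of the virtual structure sheaf. We show that ideal families account for all the relevant genus zero data of an arbitrary fivefold, including their congruences.

The use of Kawasaki's formula comes from quantum K-theory [GT, CL, Ch]. The reduction to model geometries is in the spirit of [IP, Pa, KT], although our argument is algebraic and uses no generic transversality.

## 2. Quoted results

### The Pandharipande–Zinger rules

The rules of [PZ, §§1.2, 2] define counts of chains of at most three rational curves, starting from the Aspinwall–Morrison numbers. The number $e_\beta$ is a linear combination of these counts. The rules use an auxiliary divisor $H$, which we take to be any ample divisor.

There are two kinds of rule. The first removes a cotangent class, as in
$$(H\beta)^2n_\beta(\tilde\psi\mu)=n_\beta(\mu,H^2)-2(H\beta)\,n_\beta(H\mu)+\sum_{\beta_1+\beta_2=\beta}(H\beta_1)^2n_{\beta_1\beta_2}(|;\mu).$$
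The second writes a meeting number as the contraction of two counts along the diagonal of $X$, minus excess terms. Each excess term is a count of chains of smaller total degree, and the original curve classes are specified sums of its curve classes.

We use only two facts. The first is what one obtains by unwinding the rules.

**(PZ1)** The series $\sum e_\beta q^\beta$ is a sum of terms
$$c\,\langle\Theta\rangle_{(\beta_v)}\,q^{\sum a_v\beta_v},\qquad a_v\ge1,$$
with finitely many in each degree. Here $\Theta$ is a tree whose legs and edges carry polynomials in $H$ and the Chern classes of $X$. The number $\langle\Theta\rangle_{(\beta_v)}$ is obtained by placing a primary genus zero invariant of class $\beta_v\ne0$ at each vertex and contracting along the edges with the diagonal. The coefficient $c\in\mathbb Q$ depends only on $\Theta$, the $a_v$, and the degrees $H\beta_v$.

The second is the main computation of [PZ, §§1–2].

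**(PZ2)** Let $S$ be a set of nonzero effective classes, closed under taking nonzero effective summands. Suppose all irreducible curves with class in $S$ are smooth and rational, and satisfy Conditions 1–4 of [PZ, §1.1]:

1. $H^1(C,TX|_C)=0$;
2. evaluation maps of tuples of distinct curves are transverse to the diagonals;
3. curves that meet have distinct tangents;
4. each universal curve is immersed in $X$, and a curve meeting one of its fibres is not tangent to it there.

Then, for $\beta\in S$, we have $n_{1,\beta}=0$, and $e_\beta$ equals $\int(2c_2-c_1^2)$ over the compactified family of embedded rational curves of class $\beta$.

The conditions are imposed in [PZ] on all classes at once. The computation in class $\beta$ involves only curves whose class is a summand of $\beta$, which gives the form stated here.

### Intersection theory

We use Chow groups of Artin stacks with rational coefficients [Kr], pushforward along proper morphisms of Deligne–Mumford type [BS, Appendix B], and virtual pullback [Ma]. These operations commute with each other and with Chern classes. For stacks locally of finite type, we take the limit over open substacks of finite type.

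The following formulas apply to the proper stacks of stable maps below and to their boundary strata.

**(R1) Virtual Kawasaki formula** [To]. Give the inertia stack $IZ$ the fixed part of the obstruction theory of $Z$. Then
$$\chi(Z,\mathcal O^{\rm vir}\otimes A)=\int_{[IZ]^{\rm vir}}\frac{\operatorname{ch}(\operatorname{tr}A)\,\operatorname{td}(T^{\rm fix})}{\operatorname{ch}\big(\operatorname{tr}\Lambda_{-1}(T^{\rm mov})^\vee\big)},$$
where $\operatorname{tr}$ multiplies each eigenbundle by its eigenvalue.

**(R2) Siebert's formula** [Si]. If $Z$ is closed in a smooth Deligne–Mumford stack $Y$, then $[Z]^{\rm vir}$ is the part of expected dimension of $c(TY-T^{\rm vir})\cap s(Z,Y)$.

## 3. Geometries and their data

Fix the given Calabi–Yau manifold and an ample divisor $H$. Let $\Lambda$ be its monoid of effective curve classes, and put $|\beta|=H\beta$. We call the elements of $\Lambda$ *weights*.

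For $\beta\ne0$ and $g\in\{0,1\}$, let $\mathfrak M_{g,\beta}$ be Costello's stack [Co]. It parametrizes prestable curves of genus $g$ with a weight on each component, of total weight $\beta$, whose components of weight zero are stable. It is étale over the stack of prestable curves.

Let $\mathfrak B_{g,\beta}$ parametrize triples $(C,E,L)$, where

- $C\in\mathfrak M_{g,\beta}$;
- $E$ is a rank $n$ bundle with trivialized determinant;
- $L$ is a line bundle of degree $|\gamma|$ on each component of weight $\gamma$.

This stack is smooth over $\mathfrak M_{g,\beta}$ and has affine stabilizers. Write $\pi$ for universal curves and $\omega$ for their relative dualizing sheaves, and set
$$T=R\pi_*E+T_{\mathfrak M}.$$
A *K-class* means the class of a perfect complex with a finite locally free resolution on every open substack of finite type. Such classes include $T$ and are preserved by $R\pi_*$, because $\omega\otimes L^3$ is relatively ample.

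Let $\Gamma$ be a chain of one, two or three nonzero weights with sum $\beta$, up to reversal. Let $\mathfrak M_\Gamma$ parametrize curves in $\mathfrak M_{0,\beta}$ with a set of nodes cutting them into pieces arranged as $\Gamma$. It is smooth. Base change gives a finite unramified map $\iota:\mathfrak B_\Gamma\to\mathfrak B_{0,\beta}$. Put $T_\Gamma=R\pi_*E+T_{\mathfrak M_\Gamma}$.

**Definition.** A *geometry* consists of a smooth quasi-projective $n$-fold $X$ with trivialized $K_X$, a line bundle $H$, a set $S$ of nonzero curve classes, and an assignment of weights $\varphi$. We require the following.

- Whether the class of a stable map lies in $S$ depends only on its image.
- The map $\varphi$ is additive on the classes generated by components of these images. It sends such a component $C$ to a nonzero weight of degree $HC$.
- The stacks $M_g(\beta)=\coprod_{\gamma\in S,\ \varphi(\gamma)=\beta}\overline M_{g,0}(X,\gamma)$ are proper for $g=0,1$.

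The given manifold is a geometry, with $\varphi$ the identity.

Sending $f:C\to X$ to $(C,f^*TX,f^*H)$ defines a map $\rho:M_g(\beta)\to\mathfrak B_{g,\beta}$. We have $[M_g(\beta)]^{\rm vir}=\rho^![\mathfrak B_{g,\beta}]$ and $T^{\rm vir}=\rho^*T$. Let $M_\Gamma$ be the base change of $M_0(\beta)$ to $\mathfrak B_\Gamma$.

A *datum* is a collection $D=(z_\beta,N_\beta)_{\beta\neq0}$ with
$$z_\beta\in A^{n-3}(\mathfrak B_{0,\beta})^\vee,\qquad N_\beta\in\mathbb Q.$$
Data form a $\mathbb Q$-vector space. The datum of a geometry is
$$z_\beta(\alpha)=\deg\rho^!\alpha,\qquad N_\beta=\deg[M_1(\beta)]^{\rm vir}.$$
For any datum, define $\nu_\beta$ by $\sum N_\beta q^\beta=\sum\nu_\beta G(q^\beta)$.

Call a geometry *projective* if $X$ is projective, $H$ is ample, and $S$ is closed under sums and nonzero effective summands.

**Lemma 1.** *Let $n=5$. There are linear functions $e_\beta(D)$, involving only the $z_\gamma$ with $|\gamma|\le|\beta|$, whose value on every projective geometry is $\sum_{\varphi(\beta')=\beta}e_{\beta'}(X)$.*

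*Proof.* In (PZ1), collect the terms with given $\Theta$, $a_v$ and $\varphi(\beta_v)$. They have the same coefficient. Put $\gamma=\sum\varphi(\beta_v)$.

By the splitting axiom, the sum of these $\langle\Theta\rangle$ is an integral over a boundary stratum of the pointed version of $M_0(\gamma)$. The integrand is a polynomial in the Chern classes of $E$ and $L$ at nodes and markings. Both the stratum and the integrand are pulled back from the pointed version of $\mathfrak B_{0,\gamma}$, which is proper over $\mathfrak B_{0,\gamma}$ [Co]. Pushing forward expresses the sum as $z_\gamma(\alpha)$ for a universal class $\alpha$. ∎

Equation (1) now defines linear functions $n_{1,\beta}(D)$ on all data when $n=5$.

## 4. Riemann–Roch and the proof of Theorem B

Let $\lambda$ be the Hodge line bundle in genus one, and put
$$\Pi=(1+\lambda+\lambda^2+\lambda^3)(1+\lambda+\dots+\lambda^5).$$

**Proposition 2.** *The following hold for all geometries, with remainders given by universal linear functions.*

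**(a)** *For each K-class $A$ on $\mathfrak B_\Gamma$,*
$$\chi(M_\Gamma,\mathcal O^{\rm vir}\otimes A)=z_\beta\big(\iota_*(\operatorname{ch}A\operatorname{td}T_\Gamma)\big)+R_{\Gamma,A}\big(z_\gamma:|\gamma|<|\beta|\big).$$

**(b)**
$$\chi(M_1(\beta),\mathcal O^{\rm vir})=\sum_{d\gamma=\beta}\sigma(d)\nu_\gamma+R_\beta\big(z_\gamma:|\gamma|\le|\beta|\big).$$

**(c)**
$$\chi(M_1(\beta),\mathcal O^{\rm vir}\otimes\Pi)=24\sum_{d\gamma=\beta}\sigma(d)\nu_\gamma.$$

*Proof.* **The inertia stack.** A point of $IM_g(\beta)$ is a stable map $f:C\to X$ with an automorphism $\tau$. Let $f':C'\to X$ be the stabilization of $C/\langle\tau\rangle\to X$. This construction commutes with base change. Since $f'$ has the same image as $f$, it lies in some $M_{g'}(\gamma)$ with $g'\le g$ and $|\gamma|\le|\beta|$.

Define $\mathfrak N\to\mathfrak M_{g',\gamma}$ as follows. Its fibre over $C'$ parametrizes genus $g$ stable maps $u:C\to C'$ of induced weight $\beta$, with an automorphism $\tau$, such that the stabilization of $C/\langle\tau\rangle\to C'$ is an isomorphism.

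Isomorphisms form an open and closed substack of the stable maps to fibres of the universal curve. So $\mathfrak N$ is open and closed in the relative inertia stack of a relative space of stable maps. The order of $\tau$, and hence the degree of $u$, is bounded in terms of $|\beta|$. Therefore $\mathfrak N\to\mathfrak M_{g',\gamma}$ is proper and of Deligne–Mumford type. Also, $\mathfrak N$ is smooth, being étale over the stack of prestable curves with an automorphism of finite order.

A component of $C$ that dominates a stable component of $C'$ is stable, since the points lying over nodes are nodes. Thus $f'\circ u$ is a stable map, and
$$IM_g(\beta)=\coprod_{g',\gamma}M_{g'}(\gamma)\times_{\mathfrak M_{g',\gamma}}\mathfrak N.$$

Let $p:\mathfrak N'\to\mathfrak B_{g',\gamma}$ be the base change of $\mathfrak N$. The invariant part of $R\pi_*f^*TX$ is $R\pi_*f'^*TX$. Hence the virtual class of the corresponding piece of the inertia stack is $\rho^![\mathfrak N']$.

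The triple $(C,u^*E,u^*L)$ and the action of $\tau$ are defined over $\mathfrak N'$. So the integrand $\theta$ of (R1) is pulled back from $\mathfrak N'$. This piece therefore contributes
$$\deg\rho^!\,p_*(\theta\cap[\mathfrak N']).\tag{2}$$
If $g'=0$, this is a universal linear function of $z_\gamma$.

**Proof of (a).** The same description applies to $M_\Gamma$, after adding to the definition of $\mathfrak N$ a $\tau$-invariant set of nodes of type $\Gamma$. If $|\gamma|=|\beta|$, then $\tau$ fixes every component of nonzero weight pointwise. On a stable tree this forces $\tau=1$. The identity sector gives the first term of (a).

**Proof of (b).** Suppose $g'=1$. The stack $M_1(\gamma)$ has virtual dimension zero, so only the codimension zero part of the class in (2) matters. We may compute it over the dense open locus where $C'$ is smooth.

There, $u$ is a connected $\mathbb Z/m$-torsor with $m\gamma=\beta$. The number of such torsors is the number $J_2(m)$ of surjections $\mathbb Z^2\to\mathbb Z/m$. Each has $m$ automorphisms.

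Every eigenspace of $T$ has virtual rank zero. Indeed, $E$ twisted by a degree zero line bundle has Euler characteristic zero, and translations act trivially on $H^*(C,TC)$. So $\theta$ has constant term $1$, and the sectors with $g'=1$ contribute
$$\sum_{m\gamma=\beta}\frac{J_2(m)}mN_\gamma=\sum_{d\gamma=\beta}\sigma(d)\nu_\gamma.$$
The last equality is the Dirichlet series identity
$$\frac{\zeta(s-1)}{\zeta(s+1)}\cdot\zeta(s)\zeta(s+1)=\zeta(s-1)\zeta(s).$$

**Proof of (c).** The automorphism $\tau$ acts trivially on $\lambda$ exactly when $g'=1$. Inserting $\Pi$ multiplies those contributions by $24$. It remains to show that $\operatorname{ch}(\operatorname{tr}\Pi)=0$ when $\tau$ acts on $\lambda$ by $\varepsilon\ne1$.

Choose a section of the curve étale locally, stabilize, and pull back the Weierstrass coefficients from $\overline M_{1,1}$. This gives sections $g_4$ of $\lambda^4$ and $g_6$ of $\lambda^6$ with no common zero. They are independent of the choice on the dense locus of smooth curves, so they are defined on the whole stack of prestable genus one curves. In particular $x=c_1(\lambda)$ satisfies $x^2=0$.

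If $\varepsilon=-1$, both factors of $\operatorname{ch}(\operatorname{tr}\Pi)$ are divisible by $x$, so the product vanishes.

Otherwise $\varepsilon^k=1$ for exactly one $k\in\{4,6\}$, because an invariant section $g_k$ vanishes wherever $\varepsilon^k\ne1$. The corresponding factor is divisible by $x$. The section $g_k$ is nowhere zero on this sector, so $x=0$ there. ∎

*Proof of Theorem B.* Euler characteristics are integers and $\sigma(1)=1$. Induction on $|\beta|$ in (c) gives $24\nu_\beta\in\mathbb Z$. The same induction in (b) gives the last assertion. ∎

**Definition.** A datum is *integral* if the right sides of (a) and (b) are integers for all $\beta,\Gamma,A$.

Integral data form a group, and the datum of every geometry is integral.

## 5. Classes of codimension two

From now on $n=5$. Fix $\beta$, and write $d=|\beta|$ and $\mathfrak B=\mathfrak B_{0,\beta}$. The class $T$ has rank two. Put
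$$c_i=c_i(T),\qquad \ell=\det R\pi_*(L\otimes\omega^{\lfloor d/2\rfloor}),\qquad h=c_1(\ell).$$
With $V=E-\pi^*T-\omega^{-1}$, define
$$\Delta_U=-c_2(R\pi_*\omega^{-1}),\qquad \Delta_W=2\operatorname{ch}_2R\pi_*(V\otimes\omega^{-1})-\Delta_U-c_1^2.\tag{3}$$

Suppose the universal curve is the bundle $\mathbb P(U)$ of lines in a rank two bundle $U$. Then $R\pi_*V=0$, so $V=W\otimes\mathcal O(-1)$ for a K-class $W$ of rank two. We have
$$c_1(U)+c_1(W)+c_1=0,\qquad R\pi_*(V\otimes\omega^{-1})=U\otimes W.$$
It follows that $\Delta_U$ and $\Delta_W$ are the discriminants $c_1^2-4c_2$ of $U$ and $W$.

For $\Gamma=(\beta_1,\beta_2)$, let $C_1,C_2$ be the two halves of the curve. Let $t_1,t_2$ be the first Chern classes of their tangent lines at the node, and let $\eta$ be $c_1(L)$ at the node. Put
$$v_i=-c_1\big(R\pi_*(E|_{C_i})\big)-t_1-t_2.$$
When $\beta_1=\beta_2$ the halves are unordered, and we use only $t_1+t_2$, $v_1+v_2$ and $\eta$. In either case, the classes used are first Chern classes of line bundles on $\mathfrak B_\Gamma$.

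The infinitesimal automorphisms of a pointed $\mathbb P^1$ have Chern roots $0$ and $-t_i$. So on the locus with exactly one node,
$$c_1(T_\Gamma)=-(t_1+t_2+v_1+v_2).\tag{4}$$

**Lemma 3.** *The group $A^2(\mathfrak B)$ is spanned by:*

1. *$c_1^2,\ c_2,\ h^2,\ hc_1,\ \Delta_U,\ \Delta_W$;*
2. *the pushforwards of $t_1,t_2,v_1,v_2,\eta$ for chains of length two, with the above convention for equal weights;*
3. *the classes $\iota_*[\mathfrak B_\Gamma]$ for chains of length three.*

*The classes of types 2 and 3 span the classes supported on singular curves.*

*Proof.* Stratify by the number of nodes and use excision. Curves with at least three nodes, which include those with a component of weight zero, form a locus of codimension three.

On the smooth stratum, pull back along $B\mathrm{SL}_2\to B\mathrm{PGL}_2$. This does not change rational Chow groups. Over an open substack of finite type and for $k\gg0$, there is a canonical resolution
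$$0\to\pi_*E(k-1)\otimes\mathcal O(-1)\to\pi_*E(k)\otimes\mathcal O\to E(k)\to0.$$
It presents the stack of bundles as an open substack of a vector bundle over $B(\mathrm{SL}_2\times\mathrm{GL}_a\times\mathrm{GL}_b)$. Trivializing the determinant is a $\mathbb G_m$-torsor, along which pullback on Chow groups is surjective. The choice of $L$ adds a factor $B\mathbb G_m$.

The Chow ring is therefore generated by $h$ and the Chern classes of $U,T,W$. Since $c_1(U)=0$ and $c_1(W)=-c_1$, the classes of type 1 span its degree two part.

On a nodal stratum, order the components and use the same resolution on each, twisting by a node. Gluing bundles at a node is the choice of an isomorphism of fibres, which is again an open subset of a vector bundle. Thus each stratum is irreducible.

With one node, $A^1$ is generated by $t_1,t_2,\eta$ and the first Chern classes of the $R\pi_*(E|_{C_i}(k))$. Changing $k$ changes these last classes by multiples of $t_i$. If the weights are equal, we take invariants under exchanging the components. This gives types 2 and 3. ∎

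## 6. Ideal families

**Definition.** An *ideal family of weight $\beta$* is a geometry with a smooth threefold $\mathcal C\subset X$ and a family $\pi:\mathcal C\to M$ of chains of rational curves of weight $\beta$, over a smooth projective surface. We require the following.

- The map from $M$ to the stack of prestable curves is smooth.
- The normal bundle of $\mathcal C$ is a sum $V_1\oplus V_2$ of line bundles. On each chain, $V_1$ has degree $-1$ on the first component, $V_2$ has degree $-1$ on the last, and all other degrees are zero.
- The stable maps with class in $S$ are exactly those whose image is a fibre of $\pi$.

For such a map, $H^0(f^*V_i)=0$. Hence each $M_g(\gamma)$ is, as a stack, a space of stable maps onto fibres of $\pi$. In particular $M_0(\beta)=M$ is unobstructed, and $T$ pulls back to $TM$.

Write $D(M)$ for the datum and $[M]\in A^2(\mathfrak B)^\vee$ for its component $z_\beta$. All other nonzero components $z_\gamma$ have $|\gamma|>|\beta|$.

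Suppose no fibre has two nodes, and let $Z$ be a curve of nodes. Then
$$v_i=c_1(V_i|_Z).\tag{5}$$
Indeed, $E|_{C_1}$ is filtered by $TZ$, the relative tangent bundle, two line bundles of fibre degree $-1$, and $V_2$. So $c_1R\pi_*(E|_{C_1})=c_1(TZ)+c_1(V_2|_Z)$. The relation $c_1(TX|_Z)=0$ gives (5) for $i=1$, and the other case is symmetric.

**Lemma 4.** *The whole datum $D(M)$ is a universal linear function of $[M]$.*

*Proof.* Let $\mathfrak B^+\subset\mathfrak B$ be the open locus where all weights are nonzero. Let $\mathfrak P$ be the corresponding stack of pairs $(C,L)$. It is a $\mathbb G_m$-gerbe over an open substack of $\mathfrak M_{0,\beta}$. Both $M\to\mathfrak P$ and $\mathfrak B^+\to\mathfrak P$ are smooth.

Let $\mathfrak K\to\mathfrak P$ be the proper relative space of genus $g$ stable maps onto fibres, of induced weight $\gamma$. The line bundle $L$ embeds each fibre in $\mathbb P^d$. The construction of [GP, Appendix A] embeds $\overline M_g(\mathbb P^d,|\gamma|)$ into a smooth Deligne–Mumford stack, equivariantly for $\mathrm{GL}_{d+1}$. Thus $\mathfrak K$ is closed in a stack $\mathfrak Y$ smooth over $\mathfrak P$.

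Now $M_g(\gamma)=M\times_{\mathfrak P}\mathfrak K$ is closed in the smooth stack $Y=M\times_{\mathfrak P}\mathfrak Y$. By flatness, its Segre class is the pullback of $s(\mathfrak K,\mathfrak Y)$.

The classes $TY=TM+T_{\mathfrak Y/\mathfrak P}$ and $T^{\rm vir}$ are pulled back from $\mathfrak K^+=\mathfrak B^+\times_{\mathfrak P}\mathfrak K$. By (R2), there is therefore a universal cycle class $\kappa$ on $\mathfrak K^+$ with
$$[M_g(\gamma)]^{\rm vir}=\mu^!\kappa,\qquad\mu:M\to\mathfrak B^+.$$

For $g=1$, push $\kappa$ forward to $\mathfrak B^+$. For $g=0$, the map to $\mathfrak B_{0,\gamma}$ factors through $\mathfrak K^+$. First intersect $\kappa$ with any spanning class from Lemma 3, using Chern classes and Gysin maps of boundary strata, and then push forward. These operations commute with $\mu^!$. So each entry of $D(M)$ is the value of $[M]$ on a universal class in $A^2(\mathfrak B^+)=A^2(\mathfrak B)$. ∎

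### Projective models

Let $P$ be $\mathbb P^6$ or a smooth six-dimensional quadric. Then $-K_P=\mathcal O(m)$, with $m=7$ or $6$ respectively. For $1\le r\le3$, choose general sections $x,y,w_0,\dots,w_r$ of positive degrees $a,m-a,b_0,\dots,b_r$, where $\sum b_k=m$. Consider the anticanonical hypersurface
$$xy=w_0w_1\cdots w_r.$$

Put $p_i=x/(w_0\cdots w_{i-1})$, so that $p_0=x$ and $p_{r+1}=1/y$. Regard $p_1,\dots,p_r$ as coordinates on $\mathbb P^1$-bundles over $P$. Define $X$ in their fibre product by the homogenized equations
$$p_i=w_ip_{i+1},\qquad 0\le i\le r.$$
It is covered by the charts $X_i=\{p_i\ne\infty,\ p_{i+1}\ne0\}$, on which
$$x=p_iw_0\cdots w_{i-1},\qquad y=p_{i+1}^{-1}w_{i+1}\cdots w_r,\qquad w_i=p_i\,p_{i+1}^{-1}.$$

The chosen sections have normal crossings. So $X_i$ is smooth along $xy=0$, and those of $p_i,p_{i+1}^{-1},w_k$ $(k\ne i)$ that vanish at a point form part of a coordinate system. Away from $xy=0$, smoothness follows from Bertini. Thus $X$ is a projective small resolution of the hypersurface, and $K_X$ is trivial.

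For $i<j$, put
$$M_{ij}=\{x=y=w_i=w_j=0\}\subset P,\qquad \mathcal C_{ij}=\{w_i=p_i=0\}\cap\{w_j=p_{j+1}^{-1}=0\}\subset X.$$
The charts show that $\mathcal C_{ij}\to M_{ij}$ is a family of chains. Its nodes have smoothing parameters $w_k$ for $i<k<j$. The two divisors defining $\mathcal C_{ij}$ meet transversally, and
$$V_1=\mathcal O(b_i)(-s),\qquad V_2=\mathcal O(b_j)(-s').$$
Here $s$ is the section $p_{i+1}^{-1}=0$ in $X_i$, and $s'$ is the section $p_j=0$ in $X_j$.

Every connected curve contracted by $X\to P$ is a fibre of exactly one $\mathcal C_{ij}$. Its class is $\epsilon_{i+1}+\dots+\epsilon_j$, where $\epsilon_1,\dots,\epsilon_r$ are dual to the relative hyperplane bundles of the $\mathbb P^1$-bundles.

Let $S$ consist of the nonzero classes $\sum d_k\epsilon_k$ with $d_k\ge0$. Choose any nonzero weights $\varphi(\epsilon_k)=\beta_k$. There is an ample $H$ with $H\epsilon_k=|\beta_k|$, and we may twist it by any positive power of $\mathcal O_P(1)$.

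This is a projective geometry. Sorting the classes by the support of $(d_k)$ splits it into ideal families, so
$$D(X)=\sum_{i<j}D(M_{ij}).\tag{6}$$

The hypotheses of (PZ2) hold. Every chain $C$ is unobstructed and its nodes can be smoothed independently, so $H^1(C,TX|_C)=0$. By the normalization sequence, this gives Conditions 1 and 2.

Two distinct irreducible curves that meet are fibres of some $\mathcal C_{ik}$ and $\mathcal C_{kj}$. In $X_k$ these threefolds are $\{w_i=p_{k+1}^{-1}=0\}$ and $\{p_k=w_j=0\}$. The curves are the $p_k$-axis and the $p_{k+1}^{-1}$-axis. This gives Conditions 3 and 4.

**Lemma 5.** *The elements $\sum_{i<j}[M_{ij}]$ of the projective models span $\bigoplus_\beta A^2(\mathfrak B_{0,\beta})^\vee$ over $\mathbb Q$.*

*Proof.* Every $M_{ij}$ other than $M_{0r}$ has smaller degree than $M_{0r}$. By induction on degree, it suffices to show that the $[M_{0r}]$ span. We evaluate them on the classes of Lemma 3. The evaluation is triangular, since fibres over $M_{0r}$ have at most $r$ components.

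*Case $r=3$.* The family has a positive number of fibres of type $(\beta_1,\beta_2,\beta_3)$, and no other fibres with two nodes.

*Case $r=2$.* Take $P=\mathbb P^6$. By (5), the vector $(t_1,t_2,v_1,v_2)$ is a positive multiple of
$$(a-b_0,\ 7-a-b_2,\ b_0,\ b_2).$$
For $a,b_0,b_2\in\{1,2\}$ these vectors span $\mathbb Q^4$. Twisting $H$ changes $\eta$ and leaves these four coordinates fixed.

*Case $r=1$.* Twisting $H$ by $\mathcal O_P(k)$ changes only $h^2$ and $hc_1$. They are polynomials in $k$ of degrees exactly two and one, so differences span these two coordinates.

For the others, write $b=b_0$ and set
$$\delta=(c_1^2-2c_2)+c_1^2+\Delta_U+\Delta_W.$$
The coordinate $p_1$ has degree $a-b$, and $V_1\otimes V_2^{-1}=\mathcal O(a+b-m)$. After dividing by $\deg M_{01}$, adjunction gives
$$(c_1^2,\Delta_U,\Delta_W)=\big(m^2,\ (a-b)^2,\ (a+b-m)^2\big),$$
with $\delta=7$ for $\mathbb P^6$ and $\delta=4$ for the quadric.

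Take $(a,b)=(1,1),(2,2),(1,6)$ on $\mathbb P^6$, and $(3,3)$ on the quadric. The resulting vectors $(c_1^2,\Delta_U,\Delta_W,\delta)$ are
$$(49,0,25,7),\quad(49,0,9,7),\quad(49,25,0,7),\quad(36,0,0,4).$$
They are linearly independent. ∎

By Lemmas 4 and 5, there is a unique linear map $\Phi$ from $\bigoplus_\beta A^2(\mathfrak B_{0,\beta})^\vee$ to data with $\Phi[M]=D(M)$ for every ideal family.

**Proposition 6.** *Let $\xi\in A^2(\mathfrak B_{0,\beta})^\vee$. The datum $\Phi\xi$ has $z_\beta=\xi$, and $z_\gamma=0$ for every other $\gamma$ with $|\gamma|\le|\beta|$. For all $\gamma$,*
$$n_{1,\gamma}(\Phi\xi)=0,\qquad e_\gamma(\Phi\xi)=\begin{cases}\xi(2c_2-c_1^2)&\gamma=\beta,\\0&\gamma\ne\beta.\end{cases}$$

*Proof.* The first assertion holds for ideal families, and hence in general by linearity. The displayed formulas are identities between linear functions on the direct sum. By (6), Lemma 1 and (PZ2), they hold on the spanning set of Lemma 5. ∎

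## 7. Integral generation

The projective models span only over $\mathbb Q$. To control denominators we use local models.

**Smooth local models.** Let $U,W$ be sums of two line bundles on a smooth projective surface $M$, with $\det U\otimes\det W=K_M$. Put
$$\mathcal C=\mathbb P(U),\qquad X=\operatorname{Tot}_{\mathcal C}\big(W\otimes\mathcal O(-1)\big).$$
Let $S$ consist of the positive multiples of the fibre class, and give the fibre weight $\beta$.

- If $d=|\beta|$ is odd, take $H=\mathcal O(1)\otimes\omega^{-(d-1)/2}$. Then $\ell=\det U^\vee$.
- If $d$ is even, take $H=\omega^{-d/2}\otimes\ell$, for any line bundle $\ell$ on $M$.

These are ideal families. In either parity every pair $(M,\ell)$ occurs.

On $\mathbb P^2$, consider
$$A_0=\mathcal O\oplus\mathcal O,\qquad A_1=\mathcal O(1)\oplus\mathcal O(-1),\qquad B=\mathcal O(-1)\oplus\mathcal O(-2).$$
Their discriminants are $0,4,1$. Write $[U,W]$ for the class of the model over $\mathbb P^2$, taking $\ell$ trivial when $d$ is even.

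**Lemma 7.** *If $d$ is even, then $\frac12\Phi\big([A_1,B]-[A_0,B]\big)$ is integral.*

*Proof.* Let
$$\mathcal G=\{(u,w,t)\in\mathrm{SL}_2\times\mathrm{GL}_2\times\mathrm{GL}_2:\det w\det t=1\},$$
with standard representations $\mathsf U,\mathsf W,\mathsf T$. It acts on the resolved conifold
$$Q=\operatorname{Tot}_{\mathbb P(\mathsf U)}\big(\mathsf W\otimes\mathcal O(-1)\big).$$
The two fivefolds are the $Q$-bundles associated with the $\mathcal G$-bundles $(A_i,B,T\mathbb P^2)$. Their spaces of stable maps and boundary strata are the associated bundles of those of $Q$.

Consider any Euler characteristic in Proposition 2(a) or (b). By (R1) and (R2), it depends on the obstruction theory only through $T^{\rm vir}$. This class is the one induced from the fibre plus $(1-\mathbb E^\vee)\otimes T\mathbb P^2$, where $\mathbb E$ is the Hodge bundle. We may therefore replace $\mathcal O^{\rm vir}$ by the class induced from
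$$\mathcal O^{\rm vir}_{\rm fibre}\otimes\Lambda_{-1}(\mathbb E\otimes\mathsf T^\vee).$$

Degenerating $TX$ to $T_{X/\mathbb P^2}\oplus T\mathbb P^2$ in the definition of $\rho$ also leaves the Euler characteristic unchanged. After this degeneration, the insertion $A$ is induced from an equivariant class on the fibre.

Pushing forward, the two Euler characteristics become $\chi(\mathbb P^2,\mathsf R_i)$. Here $\mathsf R_0,\mathsf R_1$ are associated with a single virtual representation $\mathsf R$ of $\mathcal G$.

The element $(-1,-1,1)$ acts trivially on $Q$, on $\mathsf T$ and on $H$. It therefore acts trivially on $\mathsf R$. So the restriction of $\mathsf R$ to $\mathrm{SL}_2\times\mathrm{SL}_2$ is an integer combination of representations
$$\operatorname{Sym}^a\mathsf U\otimes\operatorname{Sym}^b\mathsf W,\qquad a\equiv b\pmod2.$$

Replacing $A_0$ by $A_1$ changes only $\operatorname{ch}_2$. The change is half the sum of the squared weights of the first $\mathrm{SL}_2$. For the displayed representation, it equals
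$$(b+1)\binom{a+2}3.$$
The first factor is even if $a$ is odd, and the second is even if $a$ is even. Hence the two Euler characteristics differ by an even integer. ∎

**Nodal local models.** Let $r\in\{2,3\}$, and let $Z_1,\dots,Z_{r-1}\subset M$ be smooth irreducible curves, meeting transversally if $r=3$. Take a $\mathbb P^1$-bundle over $M$ with disjoint sections $s_0,s_\infty$. Blow up $s_\infty(Z_1)$. If $r=3$, then also blow up the curve over $Z_2$ in the strict transform of $s_\infty$.

The result is a family of chains $\mathcal C\to M$ whose nodes are smoothed by the equations of the $Z_k$. For any line bundle $J$ on $M$, put
$$V_1=\mathcal O(-s_0)\otimes J,\qquad V_2=K_{\mathcal C}\otimes V_1^{-1},\qquad X=\operatorname{Tot}(V_1\oplus V_2).$$

The components $\epsilon_1,\dots,\epsilon_r$ of a longest chain pair unimodularly with $s_0$ and the exceptional divisors. So we may assign them any nonzero weights and choose $H$ with the matching degrees. Let $S$ consist of the classes $\sum d_k\epsilon_k$ with all $d_k>0$.

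A stable map with class in $S$ projects onto a whole fibre of $\mathcal C$. It lies in the zero section because $H^0(f^*V_i)=0$. Thus this is an ideal family.

**Proposition 8.** *Suppose $\xi\in A^2(\mathfrak B)^\vee$ satisfies*
$$\xi\big(\iota_*(\operatorname{ch}A\operatorname{td}T_\Gamma)\big)\in\mathbb Z\quad\text{for all }\Gamma\text{ and }A.\tag{7}$$
*Then $\xi$ is an integer combination of classes of ideal families and, if $d$ is even, of $\frac12([A_1,B]-[A_0,B])$. Consequently $\Phi\xi$ is integral and $\xi(2c_2-c_1^2)\in3\mathbb Z$.*

*Proof.* Ideal families satisfy (7), so we may subtract integer multiples of them. We identify classes with their values under $\xi$.

*Step 1: two nodes.* Let $\Gamma$ have length three. Taking $A=\mathcal O$ in (7) shows that $\iota_*[\mathfrak B_\Gamma]$ is an integer. The local model given by two lines in $\mathbb P^2$ has exactly one fibre with two nodes, and its type can be prescribed. After subtracting, $\xi$ vanishes on all classes of type 3.

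*Step 2: one node.* Let $\Gamma$ have length two. Apply (7) to line bundles and use (4). It follows that $t_1,t_2,v_1,v_2,\eta$ are integers and that $t_1+t_2+v_1+v_2$ is even. For equal weights, read these statements for the symmetric classes.

Take the local model in which $Z_1$ is a section of a Hirzebruch surface. The normal bundle of $s_\infty$ prescribes $t_1$. The self-intersection of $Z_1$ prescribes $t_1+t_2$. The bundle $J$ prescribes $v_1$, and a twist of $H$ prescribes $\eta$. Each of these can be any integer.

By (4), these models realize every integer vector with $t_1+t_2+v_1+v_2=-2$. Such vectors generate the lattice with even sum. After subtracting, $\xi$ vanishes on all classes supported on singular curves.

*Step 3: smooth curves.* Condition (7) for $\mathcal O$ and $\ell^{\pm1}$ gives
$$\frac{c_1^2+c_2}{12}\in\mathbb Z,\qquad\frac{h^2\pm hc_1}2\in\mathbb Z.$$
Applied to $A-\det A-(\operatorname{rk}A-1)\mathcal O$, it gives $c_2(A)\in\mathbb Z$ for every K-class $A$.

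Hence $(c_1^2,c_2,h^2,hc_1)$ is an integer vector with $12\mid c_1^2+c_2$ and $h^2\equiv hc_1\pmod2$. This lattice is generated by
$$(9,3,0,0),\quad(8,4,0,0),\quad(9,3,1,3),\quad(8,4,0,2).$$
These come from $(\mathbb P^2,\mathcal O)$, $(\mathbb P^1\times\mathbb P^1,\mathcal O)$, $(\mathbb P^2,\mathcal O(1))$ and $(\mathbb P^1\times\mathbb P^1,\mathcal O(1,0))$. After subtracting smooth local models, only $(\Delta_U,\Delta_W)$ can be nonzero.

Suppose $d$ is odd. Put $\mathcal O(1)=L\otimes\omega^{(d-1)/2}$. Then
$$U=(R\pi_*\mathcal O(1))^\vee,\qquad W=R\pi_*(V\otimes\mathcal O(1))$$
are K-classes on $\mathfrak B$. On the smooth locus their first Chern classes are $-h$ and $h-c_1$, whose squares now have value zero. So $\Delta_U=-4c_2(U)$ and $\Delta_W=-4c_2(W)$ are multiples of four. The vectors $(4,0)$ and $(0,4)$ are realized by $[A_1,B]-[A_0,B]$ and $[B,A_1]-[B,A_0]$.

Suppose $d$ is even. By (3), $\Delta_U$ is an integer. The class $R\pi_*(V\otimes\omega^{-1})$ has first Chern class $-2c_1$ on the smooth locus, so its $c_2$ has value $-(\Delta_U+\Delta_W)/2$. Thus $\Delta_U+\Delta_W$ is even. This lattice is generated by $(1,-1)$ and $(2,0)$, which are realized by $[B,A_0]-[A_0,B]$ and $\frac12([A_1,B]-[A_0,B])$.

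This proves the first assertion. The integrality of $\Phi\xi$ follows from Lemma 7. Finally, $\int_M(2c_2-c_1^2)=-3\operatorname{sign}(M)$ for every surface $M$, and the half-difference has value zero on this class. ∎

## 8. Proof of Theorem A

Fix a degree bound $k$. List the finitely many nonzero weights with $|\beta|\le k$ in order of nondecreasing degree. Begin with $D=D(X)$, the datum of the given fivefold. It is integral.

Suppose $D$ is integral and $z_\gamma(D)=0$ for every weight $\gamma$ preceding $\beta$. Put $\xi_\beta=z_\beta(D)$. The remainder in Proposition 2(a) vanishes, so $\xi_\beta$ satisfies (7). By Proposition 8, $\Phi\xi_\beta$ is integral.

Replace $D$ by $D-\Phi\xi_\beta$. By Proposition 6, this removes $z_\beta$ and leaves the earlier components zero. After finitely many steps we obtain
$$D(X)=D'+\sum_{|\beta|\le k}\Phi\xi_\beta,$$
where $D'$ is integral and $z_\beta(D')=0$ for all $|\beta|\le k$.

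In this range, Lemma 1 gives $e_\beta(D')=0$. Hence $n_{1,\beta}(D')=\nu_\beta(D')$. The remainder in Proposition 2(b) also vanishes, so
$$\sum_{d\gamma=\beta}\sigma(d)\,n_{1,\gamma}(D')\in\mathbb Z.$$
By induction on degree, $n_{1,\beta}(D')\in\mathbb Z$.

Propositions 6 and 8 now give
$$n_{1,\beta}(X)=n_{1,\beta}(D')\in\mathbb Z,\qquad e_\beta(X)=\xi_\beta(2c_2-c_1^2)\in3\mathbb Z.$$
Since $k$ was arbitrary, these hold for every $\beta$. By (1),
$$\exp(8F_1)=\prod_\beta\Big((1-q^\beta)^{-e_\beta/3}\prod_{j\ge1}(1-q^{j\beta})^{-8n_{1,\beta}}\Big)$$
has integer coefficients. ∎
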